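\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Free boundaries for the special Lagrangian equation]
{Smooth free boundaries for singular solutions of the special Lagrangian equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine what happens to a nondegenerate $C^{1,1/3}$ singularity of the special Lagrangian equation when the data are perturbed so that the gradient graph would fold over. In every dimension $n\ge3$, the singular point of the viscosity solution opens into a smooth $(n-1)$-disc across which the gradient jumps. The Legendre transform of the solution is $C^{2,1}$ and solves a degenerate Bellman equation. Its free boundary is smooth, uniformly convex and asymptotic to an ellipsoid. For $n=3$ this proves a conjecture of Mooney and Savin.
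\end{abstract}
\maketitle

\section{Introduction}
Let $n\ge3$, and for a symmetric $n\times n$ matrix $M$ with eigenvalues $\lambda_i$ put $F(M)=\sum_i\arctan\lambda_i$. Harvey-Lawson \cite{HL1} introduced the special Lagrangian equation
\begin{equation}\label{SL}
F(D^2u)=\Theta ,
\end{equation}
whose smooth solutions have volume-minimizing gradient graphs. The constant $\Theta$ is called subcritical if $|\Theta|<(n-2)\pi/2$.

Write $x=(y,t)$ and $z=(y,s)$ with $y\in\R^{n-1}$. For a function $\phi(x)$ define the partial Legendre transform
\[
\phi^\flat(y,s)=\min_t\bigl(\phi(y,t)+st\bigr),
\]
where $(y,t)$ ranges over the domain of $\phi$. If $\phi\in C^2$ solves the degenerate Bellman equation
\begin{equation}\label{Bell}
\min\bigl\{F(D^2\phi)-\Theta-\tfrac\pi2,\ \phi_{tt}\bigr\}=0
\end{equation}
and its \emph{contact set} $\{\phi_{tt}=0\}$ is a convex body inside the domain, then $\phi^\flat$ is a viscosity solution of \eqref{SL} whose gradient jumps. The boundary of the contact set is the \emph{free boundary}.

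\subsection{Previous results}
Harvey-Lawson \cite{HL2} solved the Dirichlet problem for \eqref{SL} on balls in the viscosity sense for every phase. When $\Theta$ is not subcritical, the solutions are analytic by the estimates of Wang-Yuan \cite{WY2}. For subcritical $\Theta$, Nadirashvili-Vl\u adu\c t \cite{NV} and Wang-Yuan \cite{WY1} found solutions which are only $C^{1,1/3}$ at one point. Their gradient graphs are smooth, but have a vertical tangent line there. Worse singularities also occur.

\begin{theorem}[Mooney-Savin \cite{MS}]\label{MSthm}
On some domain in $\R^3$, equation \eqref{SL} has, for some $\Theta$, a Lipschitz viscosity solution whose gradient jumps across a compact surface with boundary and which is analytic elsewhere. Its gradient graph is not minimal.
\end{theorem}

The proof prescribes the Legendre transform on the contact set and extends it to a thin collar by the Cauchy-Kovalevskaya theorem. The domain and the boundary values are thus produced by the construction. Mooney-Shankar \cite{MSh} extended the method to all dimensions and subcritical phases, and Qiu-Tao \cite{QT} adapted it to the corresponding curvature equation. Fan \cite{Fan} showed that Sobolev conditions on a semiconvex solution rule out non-minimal gradient graphs.

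Mooney and Savin also studied a Dirichlet problem with given data \cite[Section 3]{MS}. Take the solution $w$ of $F(D^2w)=\pi/2$ near $0\in\R^3$ from \cite{WY1}, for which
\begin{equation}\label{WYw}
w=\tfrac12(x_1^2+x_2^2)+O(|x|^3),\qquad \lambda_{\min}(D^2w)=-|x|^2+O(|x|^3).
\end{equation}
Rotating its gradient graph by the angle $\theta=\arctan\e$ gives a potential $w_\e$ of phase $\pi/2+3\theta$. For $\e>0$ the Legendre transform $w_\e^*$ is multivalued near the origin. On a small fixed ball $D$, let $u_\e$ be the viscosity solution of
\begin{equation}\label{MSex}
F(D^2u_\e)=-3\theta\ \text{ in }D,\qquad u_\e=w_\e^*\ \text{ on }\p D.
\end{equation}
They proved that the gradient graph of $u_\e$ is not minimal. They conjectured that for all small $\e>0$ the function $u_\e$ has a Lipschitz singularity modeled on Theorem \ref{MSthm}, and that its Legendre transform $v$ solves
\begin{equation}\label{MSBell}
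\max\bigl\{F(D^2v)-\tfrac\pi2-3\theta,\ \det D^2v\bigr\}=0
\end{equation}
with a compact free boundary. They identified the $C^2$ regularity of $v$ and the injectivity of its gradient as the main difficulty. The regularity theory for Bellman equations with two operators in \cite{BE,CDS} does not apply here, since it needs both operators to be uniformly elliptic.

\subsection{Our results}
Let $\cL$ be an elliptic operator $\cL^{ij}\p_{ij}$ with constant coefficients and $q$ a positive definite quadratic form. We begin with the model problem
\begin{equation}\label{model}
\min\{\cL V,\ V_{tt}+q-1\}=0\ \text{ in }\R^n,\qquad V\to0\ \text{ at infinity}.
\end{equation}
Up to sign, the case $n=3$, $\cL=\Delta$, $q=|x|^2$ was proposed in \cite{MS}. We show in Proposition \ref{ell} that \eqref{model} has an explicit solution $V_0$ whose contact set is a solid ellipsoid $K_0$ centered at $0$. Our first theorem says that its structure is stable.

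\begin{theorem}\label{stab}
Let $H_\delta(x,M)$ and $G_\delta(x)$ be smooth in all variables, including the real parameter $\delta$. Assume $H_0(x,D^2V)=\cL V$ and $\p_t^2G_0=q-1$. If $\delta$ is small and $h$ is close to $V_0$ in $C^\infty(\p(4K_0))$, then the problem
\begin{equation}\label{pert}
\min\{H_\delta(x,D^2V),\ \p_t^2(G_\delta+V)\}=0\ \text{ in }4K_0,\qquad V=h\ \text{ on }\p(4K_0)
\end{equation}
has a solution $V\in C^{2,1}$ with the following properties.
\begin{enumerate}
\item The set $K=\{\p_t^2(G_\delta+V)=0\}$ is a smooth uniformly convex body, and $H_\delta(x,D^2V)>0$ in its interior.
\item $V$ is smooth up to $\p K$ from both sides, and is not $C^3$ at any point of $\p K$.
\item As $(\delta,h)\to(0,V_0)$, the body $K$ and the two smooth pieces of $V$ converge in $C^\infty$ to $K_0$ and the two pieces of $V_0$.
\end{enumerate}
\end{theorem}

Next we describe the perturbations of a $C^{1,1/3}$ singularity that we consider. Let $D\subset\R^n$ be a bounded domain containing $0$. For small $|\e|$, suppose we are given constants $\Theta_\e$ and functions $\phi_\e$, $\bar u_\e$ as follows.
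\begin{enumerate}
\item[(H1)] $\phi_\e(x)$ is smooth in $(\e,x)$ near $(0,0)$. It satisfies $F(D^2\phi_\e)=\Theta_\e+\pi/2$, $\p_t\phi_0(0)=0$, and
\[
\p_t^2\phi_\e(x)=q(x)-\e+O\bigl(|x|^3+|\e||x|+\e^2\bigr)
\]
with $q$ positive definite.
\item[(H2)] $\bar u_\e\in C(\overline D)$ equals $\phi_\e^\flat$ in a fixed neighborhood of $0$, the minimum being taken over a small interval $|t|\le r$. In a neighborhood of $\{0\}\times(\overline D\setminus\{0\})$, the function $(\e,z)\mapsto\bar u_\e(z)$ is smooth and $F(D^2\bar u_\e)=\Theta_\e$.
\end{enumerate}
When $D$ is a small ball, (H2) follows from (H1) by taking $\bar u_\e=\phi_\e^\flat$. Let $K_0$ be the ellipsoid associated with $q$ and $\cL=F^{ij}(D^2\phi_0(0))\p_{ij}$. Our main result is the following.

\begin{theorem}\label{main}
Assume {\rm(H1)} and {\rm(H2)}, and let $0\in D'\Subset D$ be open. There are $\e_0,\eta>0$ with the following property. Let $0<\e<\e_0$, and let $u\in C(\overline D)$ be a viscosity solution of $F(D^2u)=\Theta_\e$ with $|u-\bar u_\e|\le\eta\e^2$ on $\p D$. Then:
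\begin{enumerate}
\item There is a smooth compact $(n-1)$-disc $\Gamma\subset D'$ such that $u$ is analytic in $D'\setminus\Gamma$. Near $\Gamma$ the function $u$ is Lipschitz, and $u_s$ jumps at every point of $\Gamma\setminus\p\Gamma$.
\item Near $\Gamma$ we have $u=\phi^\flat$, where $\phi\in C^{2,1}(4\sqrt\e K_0)$ solves \eqref{Bell} with $\Theta=\Theta_\e$.
\item The contact set $K$ of $\phi$ is a smooth uniformly convex body, and $F(D^2\phi)>\Theta_\e+\pi/2$ in its interior. The function $\phi$ is smooth up to $\p K$ from both sides and is not $C^3$ across $\p K$.
\end{enumerate}
Moreover $\e^{-1/2}K\to K_0$ in $C^\infty$ as $\e,\eta\to0$.
\end{theorem}

No convexity or regularity of $u$ is assumed. Up to the symmetry $u\mapsto-u$, the hypotheses are met for every $n\ge3$ and every subcritical $\Theta_0$; see Section \ref{examples}. As an application we obtain the conjecture of Mooney and Savin.

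\begin{corollary}\label{cor}
For all small $\e>0$, the solution $u_\e$ of \eqref{MSex} satisfies the conclusions of Theorem \ref{main}. Near the origin its Legendre transform $v$ is a $C^{2,1}$ solution of \eqref{MSBell}. The set $\{\det D^2v=0\}$ is a smooth uniformly convex body, and $Dv$ is injective outside it.
\end{corollary}

The free boundary in Theorem \ref{MSthm} is analytic by construction. We prove $C^\infty$ regularity and do not claim analyticity.

Theorem \ref{stab} is proved by the Nash-Moser theorem, which Schaeffer \cite{Sch} used for the stability of the classical obstacle problem. Our linearized problem is not elliptic. It couples the two ends of each vertical chord of $K$, and it is singular where the chords shrink to points, somewhat like the tangential oblique derivative problem \cite{Ho}. The key step is the identity \eqref{key}, which yields an energy estimate valid across this set. Barriers and the small perturbation theorem of Savin \cite{Sa} were already applied to \eqref{MSex} in \cite{MS}. We use them at the scale of the contact set to show that $u$ coincides with one of the solutions given by Theorem \ref{stab}.

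Section 2 collects preliminary results and solves \eqref{model}. Section 3 treats the linearized problem. Theorem \ref{stab} is proved in Section 4. Theorem \ref{main} and Corollary \ref{cor} are proved in Section 5.

\textbf{Notations:} $B$ is the closed unit ball and $S=\p B$. Vertical means parallel to $e_n=\p_t$. A function is \emph{vertically affine} if it is affine on vertical segments. We write $\|\cdot\|_m$ for the norm of $H^m(S)$, and $\la\cdot,\cdot\ra$ for the inner product of $L^2(S)$. The positive constants $c,C$ may change from line to line.

\section{Preliminary results}
\subsection{Viscosity solutions}
The comparison principle holds for viscosity sub- and supersolutions of \eqref{SL} on every bounded open set \cite{HL2}. The next lemma is essentially contained in \cite{MS}.

\begin{lemma}\label{leg}
{\rm(1)} If $\phi\in C^2$ and $\phi_{tt}>0$, then the local transform $u=\phi^\flat$ is $C^2$, and $F(D^2u)=F(D^2\phi)-\pi/2$ at $s=-\phi_t$.

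{\rm(2)} Let $\phi$ be $C^2$ on a convex body $Q$. Let $O$ be an open set on which all minimizers in the definition of $\phi^\flat$ are interior points of $Q$. If at each point of $O$ some minimizer satisfies $F(D^2\phi)\le\Theta+\pi/2$, then $\phi^\flat$ is a supersolution of \eqref{SL} in $O$. If $\phi_{tt}\ge0$ and $F(D^2\phi)\ge\Theta+\pi/2$ in $Q$, then $\phi^\flat$ is a subsolution in $O$.
\end{lemma}

\begin{proof}
(1) We have $(y,s,u_y,u_s)=(y,-\phi_t,\phi_y,t)$. So the two gradient graphs differ by multiplication by $\sqrt{-1}$ in the last complex coordinate, and $F(D^2u)-F(D^2\phi)\equiv\pi/2$ modulo $\pi$. This difference is a continuous function of the matrix $D^2\phi$ on the half space $\{\phi_{tt}>0\}$. It equals $-\pi/2$ on diagonal matrices.

(2) Let $\psi$ touch $\phi^\flat$ from below at $z_0$, and let $t_0$ be a minimizer as in the statement. For $\sigma>0$, the local transform of $\phi+\sigma(t-t_0)^2$ is $C^2$ and touches $\phi^\flat$ from above at $z_0$. By (1), $F(D^2\psi(z_0))\le\Theta+O(\sigma)$, and we let $\sigma\to0$. For the second claim, $\phi^\flat$ is the locally uniform limit of the classical subsolutions $(\phi+\sigma t^2)^\flat$.
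\end{proof}

We use Savin's theorem \cite[Theorem 1.1]{Sa} in the following form. Suppose a degenerate elliptic equation has the solution $0$, and is $C^2$ and uniformly elliptic near the zero jet. Then viscosity solutions which are small in $L^\infty(B)$ are small in $C^{2,\alpha}(\frac12B)$, with constants depending only on these local bounds.

\begin{lemma}\label{savin}
Let $U_j$ be viscosity solutions of degenerate elliptic equations $\mathcal F_j(D^2U_j,DU_j,z)=0$, converging uniformly near $z_0$ to a smooth function $U$. Suppose that near the $2$-jet of $U$ at $z_0$ the $\mathcal F_j$ converge in $C^\infty$ to an operator $\mathcal F$ with $\p_M\mathcal F>0$, and that $\mathcal F(D^2U,DU,z)=0$. Then in a fixed neighborhood of $z_0$ the $U_j$ are smooth for large $j$, and $U_j\to U$ in $C^\infty$.
\end{lemma}

\begin{proof}
On a small ball, the implicit function theorem gives smooth solutions $U_j'\to U$ of $\mathcal F_j=0$ with the boundary values of $U$. Apply Savin's theorem to $U_j-U'_j$, and then the Schauder estimates.
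\end{proof}

\subsection{The model problem}
The solution of \eqref{model} is one of the ellipsoidal potentials of Ferrers \cite{Fe}. We find the ellipsoid by minimizing a function of a matrix, as Mateu-Mora-Rondi-Scardia-Verdera \cite{MMRSV} did for anisotropic Coulomb energies.

\begin{proposition}\label{ell}
There are a matrix $A>0$, a constant $m_0>0$ and a function $V_0\in C^{2,1}(\R^n)$ such that, with $K_0=\{A^{-1}x\cdot x\le1\}$,
\[
\cL V_0=m_0(1-A^{-1}x\cdot x)_+,\qquad
\p_t^2V_0+q-1\ \begin{cases}=0&\text{in }K_0,\\ >0&\text{outside }K_0.\end{cases}
\]
The function $V_0$ is a polynomial in $K_0$ and is smooth up to the boundary outside $K_0$, where $|D^kV_0|\le C_k|x|^{-1-k}$.
\end{proposition}

\begin{proof}
Choose linear coordinates in which $\cL=\Delta$. Then $\p_t$ is the derivative along some vector $e\neq0$, and $q=Qx\cdot x$ with $Q>0$. For $A\ge0$ and $\tau>0$ put
\[
R_\tau=(A+\tau I)^{-1},\qquad d_\tau=\sqrt{\det(A+\tau I)},\qquad J(A)=\int_0^\infty R_\tau e\cdot e\,\frac{d\tau}{d_\tau}.
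\]
The function $J$ is lower semicontinuous, finite for $A>0$, and at least $c|A|^{-n/2}$. Hence $2\log J(A)+\operatorname{tr}(QA)$ has a minimizer $A\ge0$. If $\det A=0$, the integrand tends to $\infty$ as $\tau\to0$, so that $\tau^{-1}(J(A+\tau I)-J(A))\to-\infty$. This contradicts minimality. Thus $A>0$, and
\begin{equation}\label{crit}
2\,dJ_A(x\otimes x)=-J(A)\,q(x).
\end{equation}

Let $p_\tau=R_\tau x\cdot x$. Define $\tau(x)=0$ in $K_0$, and by $p_{\tau(x)}=1$ outside $K_0$. Set
\[
V_0(x)=-\frac1{4J(A)}\int_{\tau(x)}^\infty(1-p_\tau)^2\frac{d\tau}{d_\tau}.
\]
The integral converges since $n\ge3$. The first two derivatives produce no terms from the lower limit. The function $\tau(x)$ is locally Lipschitz and smooth on each side of $\p K_0$, which gives the stated regularity. A direct computation gives
\[
\frac{\Delta(1-p_\tau)^2}{d_\tau}=\frac{8|R_\tau x|^2-4(1-p_\tau)\operatorname{tr}R_\tau}{d_\tau}=8\frac{d}{d\tau}\frac{1-p_\tau}{d_\tau}.
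\]
Hence $\Delta V_0=m_0(1-p_0)_+$ with $m_0=2/(J(A)d_0)$. Outside $K_0$ the function $V_0$ is harmonic and $O(|x|^{2-n})$, which gives the decay. Next,
\[
\p_t^2V_0=\frac1{J(A)}\int_{\tau(x)}^\infty I_\tau\frac{d\tau}{d_\tau},\qquad
I_\tau=(1-p_\tau)\,R_\tau e\cdot e-2(R_\tau e\cdot x)^2.
\]
The integral of $I_\tau/d_\tau$ over $(0,\infty)$ is $J(A)+2\,dJ_A(x\otimes x)$. By \eqref{crit},
\[
\p_t^2V_0+q-1=-\frac1{J(A)}\int_0^{\tau(x)}I_\tau\frac{d\tau}{d_\tau}.
\]
For $0<\tau<\tau(x)$ we have $p_\tau>1$ and so $I_\tau<0$. This finishes the proof.
\end{proof}

\subsection{Tame maps}
We use the language of smooth tame maps from Hamilton \cite{Ha}. Nonlinear differential operators and compositions of smooth tame maps are smooth tame. So is the solution of a second order elliptic Dirichlet problem as a function of its coefficients and data, near a solution at which the linearization is invertible. If a smooth tame family of linear maps has a continuous tame family of inverses, then the latter is smooth tame \cite[Theorem II.3.1.1]{Ha}. We need the implicit function theorem with quadratic error.

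\begin{theorem}[{\cite[Theorem III.3.3.1]{Ha}}]\label{NM}
Let $\cA(a,\xi)$ be a smooth tame map between tame Fr\'echet spaces with $\cA(a_0,\xi_0)=0$. Suppose that near $(a_0,\xi_0)$ there are smooth tame families of linear maps $\mathcal V(a,\xi)$ and bilinear maps $\mathcal Q(a,\xi)$ with
\[
D_\xi\cA(a,\xi)\,\mathcal V(a,\xi)f=f+\mathcal Q(a,\xi)\{\cA(a,\xi),f\}.
\]
Then any given neighborhood of $\xi_0$ contains a solution of $\cA(a,\xi)=0$ when $a$ is close enough to $a_0$.
\end{theorem}

\subsection{The vertically affine extension}
For $g\in C^\infty(S)$, let $g^e$ and $g^o$ be its even and odd parts under $t\mapsto-t$. By Whitney's theorem \cite{Wh}, the smooth even functions $g^e$ and $g^o/t$ are smooth functions of $y$ on the closed disc $|y|\le1$. Therefore
\[
\ell g=g^e(y)+t\,(g^o/t)(y)
\]
is smooth on $B$. It is the unique vertically affine extension of $g$. The map $\ell:C^\infty(S)\to C^\infty(B)$ is continuous by the closed graph theorem. Define
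\[
Ng=x\cdot D(\ell g)|_S,\qquad\text{so that}\qquad D(\ell g)=\nabla_Sg+x\,Ng\ \text{ on }S.
\]
Let $Z=\nabla_St$ be the tangential part of $e_n$. Then $Zt=1-t^2$ and $\operatorname{div}_SZ=-(n-1)t$. We put
\[
|g|_m=\|g\|_m+\|Zg\|_m .
\]

\begin{lemma}\label{Nlem}
Let $g\in C^\infty(S)$ and $v=Ng$. Then
\begin{align}
tv&=g^o/t-Zg,\label{tv}\\
Z(tv)+v^o&=-Z^2g+g^o,\label{key}
\end{align}
and $\|tv\|_k\le C_k|g|_k$ for integers $k\ge0$. Every derivative of $\ell g$, restricted to $S$, is a tame linear function of $g$.
\end{lemma}

\begin{proof}
The last component of $D(\ell g)=\nabla_Sg+xv$ is \eqref{tv}. Let $b=g^o/t$. Applying \eqref{tv} to the even function $b$ gives $tNb=-Zb$. Hence $v^o=N(tb)=g^o+tNb=g^o-Zb$. Now apply $Z$ to \eqref{tv} to get \eqref{key}.

Near the equator $\{t=0\}$ use the coordinates $(y/|y|,t)$, in which $Z=(1-t^2)\p_t$. If $f$ vanishes on the equator, then $f/t=\int_0^1(\p_tf)(\cdot,\sigma t)\,d\sigma$. Minkowski's inequality gives $\|f/t\|_k\le C_k|f|_k$. With \eqref{tv}, this proves the bound for $tv$ and also $\|Ng\|_k\le C_k\|g\|_{k+2}$. So $D(\ell g)|_S$ is tame in $g$. Since $\p_i\ell g=\ell(\p_i\ell g|_S)$, the same holds for higher derivatives.
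\end{proof}

\section{The linearized problem}
Let $\Sigma=\{1\le|x|\le4\}$. Consider an operator $L=a^{ij}\p_{ij}+b^i\p_i$ on $\Sigma$ and a vector field $\xi$ along $S$. We assume that $p=(L,\xi)$ lies in a small $C^\infty$ neighborhood of $(\cL,-x)$, and we put $\kappa_m=1+\|p\|_{C^{m+1}}$. Define
\[
\Lambda g=\xi\cdot D\psi|_S,\qquad\text{where }\ L\psi=0\text{ in }\Sigma,\quad \psi|_S=g,\quad\psi|_{4S}=0.
\]
In this section we prove the following. All constants are uniform in $p$ unless we say otherwise.

\begin{proposition}\label{inv}
The operator $P=N+\Lambda$ is a bijection of $C^\infty(S)$, and $(p,f)\mapsto P^{-1}f$ is smooth tame.
\end{proposition}

\subsection{Estimates for $\Lambda$}
\begin{lemma}\label{Lam}
For $g\in C^\infty(S)$ and a fixed differential operator $\mathcal D$ of order $m\ge1$ on $S$,
\begin{gather}
\|\Lambda g\|_{-1/2}\le C\|g\|_{1/2},\qquad\la\Lambda g,g\ra\ge c\|g\|_{1/2}^2-C\|g\|_0^2,\label{gard}\\
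\|[\mathcal D,\Lambda]g\|_{-1/2}\le C_{\mathcal D}\bigl(\|g\|_{m-1/2}+\kappa_m\|g\|_{1/2}\bigr).\label{comm}
\end{gather}
At a nonnegative maximum of $g$ we have $\Lambda g\ge cg$.
\end{lemma}

\begin{proof}
Multiply $L$ by a positive function and add an antisymmetric matrix to its leading coefficients. In this way $L\psi=0$ becomes an equation in divergence form whose outward conormal derivative on $S$ is $\xi\cdot D$. Let $\mathcal E$ be its bilinear form. Then $\mathcal E(\psi,\chi)=\la\Lambda g,\chi\ra$ for all $\chi$ vanishing on $4S$. The standard estimates for the Dirichlet problem are
\[
\|\psi\|_{L^2}\le C\|g\|_0,\qquad\|\psi\|_{H^m}\le C_m\bigl(\|g\|_{m-1/2}+\kappa_m\|g\|_{1/2}\bigr)\quad(m\ge1).
\]
With the trace theorem they give \eqref{gard}.

Let $\mathcal D$ act on each sphere $|x|=\mathrm{const}$, and put $T(\chi)=\mathcal E(\mathcal D\psi,\chi)-\mathcal E(\psi,\mathcal D^*\chi)$. Integration by parts along these spheres cancels the terms with $m+1$ derivatives of $\psi$. By interpolation,
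\[
|T(\chi)|\le C\bigl(\|\psi\|_{H^m}+\kappa_m\|\psi\|_{H^1}\bigr)\|\chi\|_{H^1}.
\]
Let $\psi'$ be the solution with boundary value $\mathcal Dg$. Then $\mathcal D\psi-\psi'\in H^1_0$ and
\[
\mathcal E(\mathcal D\psi-\psi',\chi)=T(\chi)+\la[\mathcal D,\Lambda]g,\chi\ra.
\]
Taking $\chi\in H^1_0$ bounds $\|\mathcal D\psi-\psi'\|_{H^1}$ by $C\|T\|$. Taking general $\chi$ then gives \eqref{comm}.

At a maximum of $g$, the maximum principle gives $\Lambda(g-\max g)\ge0$. Hopf's lemma gives $\Lambda1\ge c$. This proves the last claim.
\end{proof}

\subsection{The a priori estimate}
\begin{lemma}\label{apriori}
Let $\Lambda$ be any linear operator on $C^\infty(S)$ with the properties in Lemma \ref{Lam}. Fix an even integer $k_0>n$. If $g\in C^\infty(S)$ and $(N+\Lambda)g=f$, then for every even $k\ge k_0$,
\begin{equation}\label{tame}
|g|_{k+1/2}+|Ng|_{k-1/2}\le C_k\bigl(|f|_{k-1/2}+\kappa_{k+1}|f|_{k_0-1/2}\bigr).
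\end{equation}
\end{lemma}

\begin{proof}
Let $v=Ng$, $\mathcal D=(1-\Delta_S)^{k/2}$, $g_k=\mathcal Dg$ and $v_k=\mathcal Dv$. Put
\[
\mathcal N=|g|_{k+1/2}+\|v\|_k+|v|_{k-1/2},\qquad \mathcal R=|f|_{k-1/2}+\kappa_{k+1}\|g\|_{1/2}.
\]
Call a quantity \emph{negligible} if for every $\iota>0$ it is at most $\iota\mathcal N+C_{k,\iota}\mathcal R$. The equation gives $\|v\|_{-1/2}\le C\mathcal R$. By interpolation, $|g|_k$, $\|v\|_{k-1/2}$ and $|v|_{k-1}$ are negligible. We will show that $\mathcal N$ is negligible.

First, $\Lambda g_k=\mathcal Df-v_k-[\mathcal D,\Lambda]g$. By \eqref{gard} and \eqref{comm},
\[
\|g\|_{k+1/2}\le C\bigl(\mathcal R+\|v\|_{k-1/2}+\|g\|_k\bigr),
\]
so $\|g\|_{k+1/2}$ is negligible. Applying $Z\mathcal D$ to the equation gives
\begin{equation}\label{e1}
Zv_k+\Lambda Zg_k=r_1,\qquad r_1=Z\mathcal Df-[Z\mathcal D,\Lambda]g.
\end{equation}
By \eqref{comm}, $\|r_1\|_{-1/2}\le C(\mathcal R+\|g\|_{k+1/2})$, which is negligible.

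Next apply $\mathcal D$ to \eqref{key}. Since $\mathcal D$ commutes with the reflection,
\begin{equation}\label{e2}
Z(tv_k)+v_k^o=-Z^2g_k+r_2,
\end{equation}
where
\[
r_2=g_k^o-[\mathcal D,Z^2]g-[\mathcal D,Z](tv)-Z[\mathcal D,t]v.
\]
The operator $[\mathcal D,Z]$ has order $k$, and $[\mathcal D,Z^2]-2[\mathcal D,Z]Z$ has order $k$. The operators $[\mathcal D,t]$ and $Z[\mathcal D,t]-[\mathcal D,t]Z$ have order $k-1$. Using $\|tv\|_k\le C|g|_k$ from Lemma \ref{Nlem}, we get $\|r_2\|_0\le C(|g|_k+|v|_{k-1})$. This is negligible too.

Now pair \eqref{e2} with $v_k$. On the left, integration by parts gives
\[
\la Z(tv_k)+v_k^o,v_k\ra=\frac12\int_S\bigl(1+(n-2)t^2\bigr)v_k^2+\|v_k^o\|_0^2\ge\frac12\|v_k\|_0^2 .
\]
On the right, by \eqref{e1},
\begin{align*}
-\la Z^2g_k,v_k\ra&=\la Zg_k,Zv_k\ra-(n-1)\la Zg_k,tv_k\ra\\
&=-\la\Lambda Zg_k,Zg_k\ra+\la r_1,Zg_k\ra-(n-1)\la Zg_k,tv_k\ra.
\end{align*}
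Hence \eqref{gard} and the Cauchy-Schwarz inequality yield
\[
\|v_k\|_0+\|Zg_k\|_{1/2}\le C\bigl(\|r_1\|_{-1/2}+\|r_2\|_0+|g|_k\bigr).
\]
By \eqref{e1} the same bound holds for $\|Zv_k\|_{-1/2}$. These three norms, together with $\|g\|_{k+1/2}$, control $\mathcal N$. So $\mathcal N$ is negligible, and therefore $\mathcal N\le C_k\mathcal R$.

It remains to bound $\|g\|_{1/2}$. A maximum point of $g$ is also a maximum point of $\ell g$ on $B$, so $Ng\ge0$ there. The last claim of Lemma \ref{Lam}, applied to $\pm g$, gives $\|g\|_{L^\infty}\le C\|f\|_{L^\infty}$. Combine this with $\mathcal N\le C\mathcal R$ for $k=k_0$, where $\kappa_{k_0+1}$ may be assumed bounded. Interpolation and the Sobolev inequality give $\|g\|_{1/2}\le C|f|_{k_0-1/2}$.
\end{proof}

\subsection{Proof of Proposition \ref{inv}}
Let $\Lambda_*$ be the operator associated with $(\Delta,-x)$, and put $P_\tau=N+(1-\tau)\Lambda_*+\tau\Lambda$ for $\tau\in[0,1]$. The properties in Lemma \ref{Lam} are preserved by convex combinations, so \eqref{tame} holds for all $P_\tau$.

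The operator $\Lambda_*$ is diagonal in spherical harmonics. If $g$ is the restriction of a polynomial of degree at most $l$, then $\ell g$ is obtained by replacing $t^2$ with $1-|y|^2$. Hence $Ng$ is again such a restriction. Thus $P_0$ preserves these finite dimensional spaces. It is injective, so its range contains all polynomials.

Fix $p$ and an even $k\ge k_0$. Let $\mathcal X_k$ and $\mathcal Y_k$ be the completions of $C^\infty(S)$ in the norms $|g|_{k+1/2}+|Ng|_{k-1/2}$ and $|f|_{k-1/2}$. By \eqref{gard} and \eqref{comm}, the maps $P_\tau:\mathcal X_k\to\mathcal Y_k$ are bounded. By \eqref{tame} they are bounded below uniformly in $\tau$. Since $P_0$ has dense range, the method of continuity shows that $P_1$ is an isomorphism. For smooth $f$, the solutions for different $k$ agree under the natural maps $\mathcal X_{k+2}\to\mathcal X_k$. They therefore define a smooth solution of $Pg=f$.

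Estimate \eqref{tame} says that $P^{-1}$ is tame. It is continuous in $p$ by the identity $P^{-1}-P'^{-1}=P^{-1}(P'-P)P'^{-1}$. Hence it is smooth tame. \qed

\section{Stability of the free boundary and proof of Theorem \ref{stab}}
After a linear change of coordinates which preserves the vertical direction, we may assume $K_0=B$. Then $\cL V_0=m_0(1-|x|^2)_+$, and $G_0+V_0$ is vertically affine on $B$. We look for $K$ and for the value of $V$ on $\p K$. These determine $V$ on both sides, and we ask the two pieces to agree to second order.

\subsection{The matching conditions}
For small $\rho\in C^\infty(S)$ define
\[
\Psi(x)=\bigl(1+\rho^e(y)\bigr)x+(\rho^o/t)(y)\,e_n,\qquad x\in B.
\]
This is a diffeomorphism onto a smooth uniformly convex body $K$. It maps the vertical chords of $B$ affinely onto those of $K$. So $\ell_\rho\gamma=(\ell\gamma)\circ\Psi^{-1}$ is the vertically affine function on $K$ with boundary value $\gamma\circ\Psi^{-1}$. For $g$ close to $V_0|_S$, let
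\[
V^-=\ell_\rho(g+G_\delta\circ\Psi)-G_\delta,\qquad\mu=H_\delta(x,D^2V^-)\qquad\text{on }K.
\]
Let $V^+$ be the solution close to $V_0$ of
\[
H_\delta(x,D^2V^+)=0\ \text{ in }4B\setminus K,\qquad V^+\circ\Psi=g\ \text{ on }S,\qquad V^+=h\ \text{ on }4S.
\]
We pull this problem back to $\Sigma$ by $\widetilde\Psi(x)=x+\chi(|x|)(\Psi-\mathrm{id})(x/|x|)$. Here $\chi$ is a cutoff equal to $1$ near $1$ and to $0$ near $4$. Then $V^+\circ\widetilde\Psi$ is a smooth tame function of $(\delta,h,\rho,g)$.

In what follows, $x\in S$, and functions on either side of $\p K$ are evaluated at $\Psi(x)$. Write $E=V^--V^+$ for the difference of the jets along $\p K$, and define
\[
\cA(\delta,h;\rho,g)=(\cA_1,\cA_2)=(x\cdot DE,\ \mu)\in C^\infty(S)^2.
\]
Only the jets along $S$ of the extensions $\ell(\cdot)$ enter $\cA$. So $\cA$ is smooth tame by Lemma \ref{Nlem}. It vanishes at the base point $(0,V_0;0,V_0)$.

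Let $\nu$ be the normal to $\p K$ at $\Psi(x)$ with $\nu\cdot x=1$. Since $E=0$ on $\p K$, we have $DE=\cA_1\nu$. Tangential differentiation of this identity gives all entries of $D^2E$ except the normal-normal one. That entry is determined by
\[
\cA_2=H_\delta(\cdot,D^2V^-)-H_\delta(\cdot,D^2V^+)=\overline H^{ij}E_{ij},
\]
where $\overline H^{ij}$ is an average of $\p_MH_\delta$ and is positive definite. We conclude that
\begin{equation}\label{lin}
\text{$DE$ and $D^2E$ are smooth tame linear functions of $\cA$.}
\end{equation}
Here and below the coefficients may depend on $(\delta,h,\rho,g)$.

\subsection{An approximate inverse}
Consider a variation $(\dot\rho,\dot g)$, and put
\[
\zeta=\dot\Psi|_S=\dot\rho^ex+(\dot\rho^o/t)e_n,\qquad\gamma=\dot g-\zeta\cdot DV^+ .
\]
Let $\dot V^\pm$ be the variations of $V^\pm$ at fixed points of $\R^n$. Then $\dot V^+$ solves the linearized equation, with boundary values $\gamma$ on $\p K$ and $0$ on $4S$. Also $\dot V^-=\ell_\rho(\gamma-\zeta\cdot DE)$. We have
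\[
\dot\cA_1=x\cdot D(\dot V^--\dot V^+)+D^2E(x,\zeta),\qquad
\dot\cA_2=H^{ij}\p_{ij}\dot V^-+\zeta\cdot D\mu,
\]
where $H^{ij}=\p_MH_\delta(\cdot,D^2V^-)$. The vector $\zeta-(\zeta\cdot\nu)x$ is tangent to $\p K$, so the derivative of $\mu$ along it is a derivative of $\cA_2$. Write $\equiv$ for equality up to smooth tame terms which are bilinear in $\cA$ and $\zeta$. By \eqref{lin},
\begin{equation}\label{tri}
\dot\cA_1\equiv x\cdot D(\ell_\rho\gamma-\dot V^+),\qquad
\dot\cA_2\equiv H^{ij}\p_{ij}\ell_\rho\gamma+(x\cdot D\mu)\,\zeta\cdot\nu .
\end{equation}

By the chain rule,
\[
x\cdot D\ell_\rho\gamma=\bigl((D\Psi)^{-1}x\bigr)\cdot\nabla_S\gamma+c_\rho N\gamma,\qquad c_\rho=x\cdot(D\Psi)^{-1}x .
\]
The function $\psi=\dot V^+\circ\widetilde\Psi$ solves an equation $L\psi=0$ on $\Sigma$ without zeroth order term, and $\nabla_S\gamma=\nabla_S\psi$. So the first relation in \eqref{tri} reads
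\[
\dot\cA_1\equiv c_\rho(N+\Lambda)\gamma,
\]
with $\Lambda$ as in Section 3. The pair $(L,\xi)$ is a smooth tame function of $(\delta,h,\rho,g)$. At the base point it equals $(\cL,-x)$, and there $c_\rho=1$ and $x\cdot D\mu=-2m_0$.

We can also prescribe $\zeta\cdot\nu$. Indeed $c_\rho\nu=(D\Psi)^{-T}x$ and $D\Psi\,e_n=(1+\rho^e)e_n$, so
\[
c_\rho\,\zeta\cdot\nu=c_\rho\dot\rho^e+\frac{\dot\rho^o}{1+\rho^e}.
\]
The even part of this equation determines $\dot\rho^e$, and then the odd part determines $\dot\rho^o$.

Given $(f_1,f_2)$, we now set $\gamma=P^{-1}(f_1/c_\rho)$ by Proposition \ref{inv}. We choose $\dot\rho$ so that the second right-hand side in \eqref{tri} equals $f_2$, and we put $\dot g=\gamma+\zeta\cdot DV^+$. This is a smooth tame family $\mathcal V$ as required in Theorem \ref{NM}. Hence for $(\delta,h)$ close to $(0,V_0)$ there is a solution $(\rho,g)$ of $\cA=0$. It can be chosen to converge to $(0,V_0|_S)$ as $(\delta,h)\to(0,V_0)$.

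\subsection{Proof of Theorem \ref{stab}}
Let $V=V^-$ on $K$ and $V=V^+$ outside $K$. By \eqref{lin} the two pieces agree to second order on $\p K$, so $V\in C^{2,1}$. Property (3) follows from the continuity of $\ell$. We must check the two strict inequalities.

The function $\mu\circ\Psi$ vanishes on $S$ and is $C^2$-close to $m_0(1-|x|^2)$ on $B$. It is therefore strictly concave, and positive in the interior.

For the other inequality, extend the functions of $y$ which define $\Psi$ and $\ell(g+G_\delta\circ\Psi)$ beyond the unit disc by a continuous linear extension operator \cite{Se}. Then $\Psi$ and $V^-\circ\Psi$ are defined on $\frac32B$, and $(G_\delta+V^-)\circ\Psi$ is still vertically affine. With $\varrho=|x|^2-1$ we can write
\[
(V^+-V^-)\circ\Psi=\omega\varrho^3\qquad\text{on }1\le|x|\le\tfrac32 ,
\]
where $\omega$ converges in $C^\infty$ to its value at the base point. At the base point $\cL(\omega\varrho^3)=m_0\varrho+O(\varrho^2)$, so $\omega>0$ on $S$. Thus $\omega\ge c$ near $S$, uniformly for $(\delta,h)$ near $(0,V_0)$. This shows that $V$ is not $C^3$ at any point of $\p K$. Moreover,
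\[
(1+\rho^e)^2\,\bigl(\p_t^2(G_\delta+V^+)\bigr)\circ\Psi=\p_t^2(\omega\varrho^3)
=\varrho\bigl(24\omega t^2+6\omega\varrho+12\omega_tt\varrho+\omega_{tt}\varrho^2\bigr).
\]
The last bracket is at least $12\omega t^2+6\omega\varrho-C\varrho^2$. It is positive for $0<\varrho\le\varrho_0$, with $\varrho_0$ uniform. On the rest of $4B\setminus K$, we have $\p_t^2(G_\delta+V^+)>0$ by Proposition \ref{ell} and property (3). So $V$ solves \eqref{pert} and its contact set is exactly $K$. \qed

\section{The structure of the viscosity solution and proof of Theorem \ref{main}}
It suffices to consider sequences $\e\to0^+$ and $\eta\to0$, with solutions $u$ as in the theorem, and to prove the conclusions far enough along the sequence. We omit the index. Put $\delta=\sqrt\e$, and regard $\phi_\e$ as a function on $Q=\{|y|\le r,\ |t|\le r\}$. Decreasing $r$ does not change $\phi_\e^\flat$ near the origin for small $\e$.

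\subsection{The rescaled equation}
Let $\alpha(y)=\phi_\e(y,0)$ and $\beta(y)=\p_t\phi_\e(y,0)$. For $\lambda\ge\delta$ put $\sigma=\e/\lambda^2$, and define $G_{\lambda,\sigma}$ and $H_{\lambda,\sigma}$ by
\begin{gather*}
\phi_\e(x)=\alpha(y)+t\beta(y)+\lambda^4G_{\lambda,\sigma}(x/\lambda),\\
H_{\lambda,\sigma}(x,M)=\lambda^{-2}\bigl[F\bigl(D^2\phi_\e(\lambda x)+\lambda^2M\bigr)-F\bigl(D^2\phi_\e(\lambda x)\bigr)\bigr].
\end{gather*}
By (H1), both extend smoothly across $\lambda=0$ as functions of $(\lambda,\sigma,x,M)$. With $\la x\ra=1+|x|$ we have, on $\lambda^{-1}Q$ and for bounded $M$,
\begin{equation}\label{exp}
\p_t^2G_{\lambda,\sigma}=q-\sigma+O(\lambda\la x\ra^3),\qquad
H_{\lambda,\sigma}(x,M)=\cL^{ij}M_{ij}+O(\lambda\la x\ra|M|).
\end{equation}
We abbreviate $G_\delta=G_{\delta,1}$ and $H_\delta=H_{\delta,1}$. These satisfy the hypotheses of Theorem \ref{stab}. The matching rescaling $U^\lambda$ of $u$ is defined by
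\begin{equation}\label{resc}
u(y,s)=\alpha(y)+\lambda^4U^\lambda\Bigl(\frac y\lambda,\frac{s+\beta(y)}{\lambda^3}\Bigr).
\end{equation}
Under \eqref{resc}, the transform of $\alpha+t\beta+\lambda^4\Phi(x/\lambda)$ corresponds to $\Phi^\flat$.

Writing $\lambda^{-2}(F(D^2u)-\Theta_\e)$ in terms of $U=U^\lambda$ gives a degenerate elliptic operator $\mathcal F_{\lambda,\sigma}(D^2U,DU,z)$. Where $U$ is $C^2$ and $U_{ss}<0$, it is locally the transform of $\Phi=\max_s(U-ts)$. Lemma \ref{leg} then gives
\begin{equation}\label{FH}
\mathcal F_{\lambda,\sigma}=H_{\lambda,\sigma}\bigl(x,D^2\Phi-D^2G_{\lambda,\sigma}(x)\bigr),\qquad x=(y,U_s).
\end{equation}
Here $D^2\Phi$ is a smooth function of $D^2U$, whose differential is congruence by an invertible matrix. So on jets with $U_{ss}<0$, the operator $\mathcal F_{\lambda,\sigma}$ is smooth and strictly elliptic up to $\lambda=0$. Lemma \ref{savin} applies near such jets.

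Put $\Phi_0=G_0+V_0$ on $\R^n$, $U_0=\Phi_0^\flat$ and $\Pi(x)=(y,-\p_t\Phi_0(x))$. By Proposition \ref{ell}, the proper map $\Pi$ is a diffeomorphism from $\R^n\setminus K_0$ onto $\R^n\setminus\Gamma_0$, where $\Gamma_0=\Pi(K_0)$. Off $\Gamma_0$, the function $U_0$ is smooth, satisfies $\p_s^2U_0<0$, and solves $\mathcal F_{0,1}=0$. Likewise $G_{0,0}^\flat$ is smooth off the origin, where $\p_s^2G_{0,0}^\flat<0$ and $\mathcal F_{0,0}=0$.

\subsection{The $C^0$ estimate}
\begin{proposition}\label{C0}
We have $|u-\bar u_\e|\le C\delta^4$ on $D$, and $U^\delta\to U_0$ locally uniformly. If $\lambda\to0$ and $\lambda/\delta\to\infty$, then $U^\lambda\to G_{0,0}^\flat$ locally uniformly.
\end{proposition}

\begin{proof}
Let $|x|_*$ be the Euclidean norm in coordinates where $\cL=\Delta$. Let $W=(R^2+|x|_*^2)^{-1/4}$, with $R$ so large that $D^2W<0$ on $2K_0$. Since $n\ge3$,
\[
\cL W\le-c\la x\ra^{-5/2},\qquad|D^2W|\le C\la x\ra^{-5/2}.
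\]
For a constant $C_1$ to be chosen, put
\[
W^\pm=V_0\pm C_1\sqrt\delta\,W,\qquad\phi^\pm=\phi_\e+\delta^4W^\pm(x/\delta)\quad\text{on }Q.
\]
On $\delta^{-1}Q$ we have $\delta\la x\ra\le Cr$ and $|D^2V_0|\le C\la x\ra^{-3}$. By \eqref{exp},
\[
\bigl|H_\delta(x,D^2W^\pm)-\cL W^\pm\bigr|\le C(1+C_1r)\sqrt\delta\,\la x\ra^{-5/2}.
\]
Take $r$ small and then $C_1$ large. Since $\cL V_0$ is nonnegative and vanishes off $K_0$, we get
\[
F(D^2\phi^-)>\Theta_\e+\tfrac\pi2\ \text{ in }Q,\qquad F(D^2\phi^+)<\Theta_\e+\tfrac\pi2\ \text{ in }Q\setminus\delta K_0.
\]
Also
\[
\delta^{-2}\phi^\pm_{tt}(\delta x)=\p_t^2\Phi_0\pm C_1\sqrt\delta\,W_{tt}+O(\delta\la x\ra^3).
\]
On $2K_0$ the second term dominates the third. Outside $2K_0$ the first term is at least $c\la x\ra^2$, and it dominates the other two if $r$ is small. Hence $\phi^-_{tt}>0$ in $Q$, and $\phi^+_{tt}<0$ in $\delta K_0$. In particular no minimizer for $(\phi^+)^\flat$ lies in $\delta K_0$.

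Fix a small ball $\{|z|\le2d\}\subset D$ on which $\bar u_\e=\phi_\e^\flat$ and all minimizers are interior. By Lemma \ref{leg}, $(\phi^-)^\flat$ is a subsolution and $(\phi^+)^\flat$ is a supersolution there. For $d\le|z|\le2d$ the minimizers stay a fixed distance from the origin. In that region $\p_t^2\phi_\e\ge c$ and $\phi^\pm-\phi_\e=O(\delta^5)$ in $C^3$. So $(\phi^\pm)^\flat-\bar u_\e=O(\delta^5)$ in $C^2$ on this annulus.

Use a fixed cutoff on the annulus to get functions $u^\pm$ on $\overline D$, equal to $(\phi^\pm)^\flat$ for $|z|\le d$ and to $\bar u_\e$ for $|z|\ge2d$. Then $u^-+C\delta^5|z|^2$ is a subsolution and $u^+-C\delta^5|z|^2$ is a supersolution in $D$. The comparison principle gives
\[
u^--\eta\delta^4-C\delta^5\le u\le u^++\eta\delta^4+C\delta^5 .
\]
This proves the first claim. It also shows that for $|z|\le d$,
\[
\bigl|u-\bigl(\phi_\e+\delta^4V_0(\cdot/\delta)\bigr)^\flat\bigr|\le(\eta+C\sqrt\delta)\,\delta^4 .
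\]
Finally, $G_{\lambda,\sigma}$ and $\p_tG_{\lambda,\sigma}$ vanish at $t=0$, and $\p_t^2G_{\lambda,\sigma}\ge q/2-2$ on $\lambda^{-1}Q$. So after rescaling, the minimizers stay bounded when $z$ does. The two convergence statements follow.
\end{proof}

\subsection{Identification of the solution}
Write $U=U^\delta$. By Proposition \ref{C0} and Lemma \ref{savin}, $U\to U_0$ in $C^\infty$ on compact subsets of $\R^n\setminus\Gamma_0$. Fix $s_*>\max_{5K_0}|\p_t\Phi_0|$ and define
\[
\Phi(y,t)=\max_{|s|\le s_*}\bigl(U(y,s)-ts\bigr)\qquad\text{on }5K_0.
\]
For $x\notin K_0$, the corresponding maximum for $U_0$ is attained only at $\Pi(x)\notin\Gamma_0$, and it is nondegenerate. Hence $\Phi\to\Phi_0$ in $C^\infty$ on compact subsets of $5K_0\setminus K_0$. By \eqref{FH}, $H_\delta(x,D^2(\Phi-G_\delta))=0$ on these subsets.

Apply Theorem \ref{stab} with $h=(\Phi-G_\delta)|_{\p(4K_0)}$. Let $V$ be the solution and $\widetilde K$ its contact set. Put $\widetilde\Phi=G_\delta+V$ on $4K_0$, and $\widetilde U=\widetilde\Phi^\flat$. Let $O$ be the image under $\Pi$ of the interior of $3K_0$. It is a bounded open neighborhood of $\Gamma_0$ with boundary $\Pi(\p(3K_0))$.

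\begin{proposition}\label{ident}
Far enough along the sequence, $U=\widetilde U$ in $O$.
\end{proposition}

\begin{proof}
Since $\widetilde\Phi\to\Phi_0$, the minimizers defining $\widetilde U$ on $\overline O$ are interior points of $4K_0$. Since $\widetilde\Phi$ is vertically affine on $\widetilde K$, one minimizer always lies outside the interior of $\widetilde K$. By Lemma \ref{leg}, $\widetilde U$ corresponds under \eqref{resc} to a viscosity solution of \eqref{SL} with phase $\Theta_\e$.

For $(y,t)\in4K_0$ and $|s|\le s_*$, the definitions give
\begin{equation}\label{young}
U(y,s)\le\Phi(y,t)+st,\qquad\widetilde U(y,s)\le\widetilde\Phi(y,t)+st.
\end{equation}
Let $\Omega$ be the open shell between $\p(2K_0)$ and $\p(4K_0)$. Fix a compact neighborhood $\mathcal C\subset\Omega$ of $\p(3K_0)$, and put $m=\max_{\mathcal C}|\Phi-\widetilde\Phi|$.

Let $(y,s)\in\p O$. Each inequality in \eqref{young} is an equality for some $t$ with $(y,t)\in\mathcal C$. Indeed, by the smooth convergence we can take $t=U_s$ in the first and $t=\widetilde U_s$ in the second. Hence $|U-\widetilde U|\le m$ on $\p O$. By the comparison principle, $|U-\widetilde U|\le m$ in $O$.

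Now let $(y,t)\in\p(2K_0)$. Each inequality in \eqref{young} is an equality for some $s$ with $(y,s)\in O$, namely $s=-\Phi_t$ and $s=-\widetilde\Phi_t$. Hence $|\Phi-\widetilde\Phi|\le m$ on $\p(2K_0)$.

In $\Omega$ the difference $\Phi-\widetilde\Phi$ solves a linear uniformly elliptic equation without zeroth order term, and it vanishes on $\p(4K_0)$. We have shown that its absolute value attains its maximum over $\overline\Omega$ on $\mathcal C$. The strong maximum principle gives $m=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Put $\phi=\phi_\e+\delta^4V(x/\delta)$ and $K=\delta\widetilde K$. Let $O_\e$ be the set corresponding to $O$ under \eqref{resc}. By Proposition \ref{ident}, $u=\phi^\flat$ in $O_\e$. On $K$ we have $\phi=a(y)+tb(y)$, where $a$ and $b$ are smooth on the projection $K'$ of $K$ to $\R^{n-1}$. Let
\[
\Gamma=\{(y,-b(y)):y\in K'\}\subset O_\e .
\]
This is a smooth compact disc. Statements (2) and (3), and the convergence of $\e^{-1/2}K$, follow from Theorem \ref{stab}.

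In $O_\e$ the function $u$ is locally a minimum of uniformly Lipschitz functions. At a point of $\Gamma$ the minimizers form the vertical chord of $K$ over $y$. So $u_s$ jumps there by the length of that chord, which is positive off $\p\Gamma$. At a point of $O_\e\setminus\Gamma$ the minimizer is unique and lies outside $K$, where $\phi_{tt}>0$. So $u$ is smooth near such a point.

We claim that $u$ is also smooth near every point of $D'\setminus O_\e$. Otherwise, along a subsequence, there are singular points $z=(y,s)\in D'\setminus O_\e$ converging to some $z_0\in D$. If $z_0\ne0$, then $u\to\bar u_0$ near $z_0$, and Lemma \ref{savin} gives a contradiction. If $z_0=0$, then
\[
\lambda=\max\bigl\{\delta,\ |y|,\ |s+\beta(y)|^{1/3}\bigr\}\to0.
\]
Pass to a further subsequence. If $\lambda/\delta$ is bounded, the points rescaled by $\delta$ converge to a point outside $O$. Near that point $U^\delta\to U_0$ smoothly. If $\lambda/\delta\to\infty$, the points rescaled by $\lambda$ converge to a point other than the origin. Near that point $U^\lambda\to G_{0,0}^\flat$ smoothly, by Proposition \ref{C0} and Lemma \ref{savin}. Both cases are contradictions.

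Thus $u$ is smooth in $D'\setminus\Gamma$. It is analytic there because \eqref{SL} is analytic and elliptic. \qed

\subsection{Proof of Corollary \ref{cor} and further examples}\label{examples}
\begin{proof}[Proof of Corollary \ref{cor}]
Write the variable of $w_\e$ as $(x',t)$, and define near the origin
\[
\phi_\e(y,t)=\max_{x'}\bigl(x'\cdot y-w_\e(x',t)\bigr).
\]
The argument of Lemma \ref{leg}(1) and a computation of Jacobians give
\begin{equation}\label{dual}
F(D^2\phi_\e)=\pi-F(D^2w_\e),\qquad\p_t^2\phi_\e=-\frac{\det D^2w_\e}{\det D^2_{x'}w_\e}.
\end{equation}
By \eqref{WYw}, $\p_t^2\phi_0=|x|^2+O(|x|^3)$. The matrix $D^2w_\e(0)$ is diagonal with last entry $\e$, so $\p_t^2\phi_\e(0)=-\e$. Hence (H1) holds with $q=|x|^2$ and $\Theta_\e=-3\theta$.

The values of $w_\e^*(y,s)$ are the critical values of $t\mapsto\phi_\e(y,t)+st$. Let $\bar u_\e$ be the least of them. Since $Dw$ is injective and $D^2w$ is invertible away from the origin \cite{WY1}, condition (H2) holds. So Theorem \ref{main} applies to $u_\e$.

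Let $\phi$ be the function it provides. Its Hessian tends uniformly to $\operatorname{diag}(1,1,0)$. The Legendre transform of $u_\e=\phi^\flat$ is therefore the $C^{2,1}$ function
\[
v(x',t)=\max_y\bigl(x'\cdot y-\phi(y,t)\bigr).
\]
The relations \eqref{dual} hold for the pair $(\phi,v)$, and they turn \eqref{Bell} into \eqref{MSBell}. The set $\{\det D^2v=0\}$ is the image of $K$ under $(y,t)\mapsto(\phi_y,t)$. After rescaling by $\delta$, the restriction of this map to $K$ converges smoothly to the identity. So the image is a smooth uniformly convex body. Finally $Dv=(y,-\phi_t)$. It is injective outside this body, because $\phi_{tt}\ge0$ with strict inequality off $K$.
\end{proof}

We finish by checking that (H1) can be satisfied in every dimension. Fix $a>0$ and a nonzero harmonic quadratic form $\beta(y)$. Consider
\[
\tfrac a2|y|^2+\alpha_4(y)+t\beta(y)+\tfrac k{12}\bigl(6|y|^2t^2+t^4\bigr),
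\]
where $\alpha_4$ is a quartic form. The phase of this polynomial is $(n-1)\arctan a$, plus a quadratic form with no terms $ty_i$, plus $O(|x|^3)$. The coefficient of $t^2$ is
\[
k\Bigl(1+\frac{n-1}{1+a^2}\Bigr)-\frac{a|D^2\beta|^2}{(1+a^2)^2},
\]
which vanishes for one value $k>0$. We then choose $\alpha_4$ to cancel the terms which are quadratic in $y$.

Let $\phi_\e$ be the Cauchy-Kovalevskaya solution with the same Cauchy data on $t=0$ and with phase $(n-1)\arctan a-\arctan\e$. Then $\phi_0$ has the polynomial above as its $4$-jet, and $\p_t^2\phi_\e(0)=-\e$. So (H1) holds with $q=k|x|^2$. As $a$ varies, $\Theta_0$ takes every value in $(-\pi/2,(n-2)\pi/2)$. The symmetry $u\mapsto-u$ gives the remaining subcritical phases.

\end{document}
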